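\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs,float}
\usepackage[colorlinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\sP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\AW}{\mathcal{AW}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Optimal Stopping from Polynomially Many Scenarios}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
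\maketitle

\begin{abstract}
Empirical measures that converge in the \textit{adapted Wasserstein distance} are built so that dynamic problems, such as optimal stopping, can be solved on finitely many scenarios. Accuracy $\eps$ in that distance takes a number of scenarios exponential in the dimension $d$ and the horizon $T$. For general processes, the known methods that avoid the dimension are exponential either in $T$ or in $1/\eps$.

We show that optimal stopping requires none of these exponential costs. For every process whose conditional laws can be sampled and every payoff in $[0,1]$, the optimal stopping value can be computed within $\eps$ from $O(T^2\eps^{-\kappa})$ samples and operations, where $\kappa$ is an absolute constant. No regularity, Markov property or basis of functions is assumed. The scenario tree is grown adaptively, and this is necessary: if its shape is fixed beforehand, the optimal size is $T^{\Theta(\log(1/\eps))}$ for $T\ge1/\eps$. The upper bound for fixed shapes comes from a dual iteration whose error halves with each level of nested conditional expectation, whatever the horizon.
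\end{abstract}

\section{Introduction}
\label{sec:intro}
The \textit{adapted Wasserstein distance} ($\AW$-distance) is designed for replacing a stochastic process by a simpler one without changing the values of dynamic decision problems. Optimal stopping is the basic such problem. Its value is Lipschitz in the $\AW$-distance, and stopping values generate the adapted topology \cite{BBBE20}. This suggests a general method: find a scenario tree close to the process in the $\AW$-distance, and run backward induction on it. The plain empirical measure cannot serve as that tree, which led to the smoothed and the adapted empirical measures of \cite{PP16,BBBW22}.

Hou \cite{Hou24} proves general convergence theorems for the smoothed empirical measure, including the rate $N^{-1/2}$ at a fixed bandwidth. He also combines smoothing with projection onto a grid, obtaining a discrete estimator with as many scenarios as one likes. This raises the question of how many scenarios are needed. If the goal is accuracy $\eps$ in the $\AW$-distance, the answer is exponential in $dT$, even when the law is known (Example~\ref{ex:aw}). But the distance is a means of obtaining optimal values. We therefore ask: \textit{given a model from which scenarios can be generated, how many of them does it take to compute an optimal stopping value?} The model may be a smoothed empirical measure, a trained autoregressive generator, or a discretized stochastic differential equation.

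For general processes there are two kinds of answers, both independent of $d$. Backward induction on a complete random tree uses $(T/\eps)^{O(T)}$ samples \cite{BG97}. Goldberg and Chen \cite{GC18} achieve a cost polynomial in $T$ for each fixed accuracy, namely $e^{O(\eps^{-2})}T^{O(1/\eps)}$. To our knowledge, it has remained open whether the cost can be polynomial in $T$ and $1/\eps$ together. We prove that it can. Our contributions are the following.
\begin{itemize}
\item We give an algorithm of cost $O(T^2\eps^{-\kappa})$ for arbitrary processes and bounded payoffs, with an absolute exponent $\kappa$ (Theorem~\ref{thm:main}). It also yields an $\eps$-optimal stopping rule in polynomial time (Corollary~\ref{cor:rule}), and it applies to smoothed empirical measures without any grid (Corollary~\ref{cor:semp}).
\item We determine, up to a constant in the exponent, the size needed by trees whose shape is chosen before sampling. It is quasi-polynomial (Theorem~\ref{thm:fixed}).
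\item We give an explicit dual iteration with error $2^{-k}$ after $k$ levels of nesting (Theorem~\ref{thm:dual}). The corresponding error in \cite{GC18} is of order $1/k$.
\end{itemize}

The main algorithm alternates two reductions. If the payoff ranges over an interval of length $R\eps$, then a number of decision times polynomial in $R$ suffices, whatever the horizon. If crude approximations of the value function are available, then subtracting a martingale shrinks $R$ to $R^{9/10}$. After $O(\log\log(1/\eps))$ rounds, both the range and the horizon are absolute constants. The crude approximations come from the algorithm itself, run at lower accuracy.

\paragraph{Related Literature.}
Rates of convergence in the $\AW$-distance are studied in \cite{BBBW22,AH24,Hou24,AHP25}, and for its smoothed version in \cite{Hou24,BLPW24,LPW25,Wan26}. For approximation by finitely supported laws see \cite{PP26,HY26}. These works approximate the whole law, and hence all Lipschitz problems at once. We treat one payoff at a time.

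Regression methods for optimal stopping \cite{LS01} rely on a good basis of functions, and mesh methods \cite{BKS20} on transition densities. Multilevel estimators \cite{ZWBG23,SW23} reach or approach the cost $\eps^{-2}$ for fixed $T$, with bounds that grow at least exponentially in $T$. For general Markov decision processes, an exponential dependence on the horizon cannot be avoided \cite{KMN02}.

Several of our tools have precedents. Martingale duality is due to Rogers and to Haugh and Kogan \cite{Rog02,HaK04}, and Andersen and Broadie \cite{AB04} obtain the martingale from a stopping rule by inner simulation. Our dual iteration adds a truncation to that of Chen and Glasserman \cite{CG07}. Its analysis uses a prophet inequality in the spirit of \cite{HiK83}, a connection already made in \cite{GC18}. Stopping at randomly offered times appears in \cite{DW02}, and Lemma~\ref{lem:energy} is an estimate of the type found in \cite{BP90}. Recursion over coarser accuracies is familiar from multilevel Picard methods \cite{HJK20}. Our lower bound combines examples on the timing of information, as in \cite{HoK84,BBP21}, with the counting argument behind order shattering \cite{ARS02}.

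\paragraph{Organization of the paper.}
Section~\ref{sec:main} contains the sampling model and the statements. The two reductions are developed in Sections~\ref{sec:horizon} and~\ref{sec:range}, and Section~\ref{sec:adaptive} assembles them into the algorithm. Section~\ref{sec:fixed}, on trees of fixed shape, can be read independently. Standard Monte Carlo bounds are recalled in Appendix~\ref{sec:appendix}.

\paragraph{Notations.}
A history of length $t\in\{0,\dots,T\}$ is a point $x_{1:t}\in\R^{dt}$, and $\|x_{1:t}\|=\sum_{s\le t}|x_s|$. For a law $\mu\in\calP(\R^{dT})$ we fix Borel versions $\mu_{x_{1:t}}$ of the conditional laws of the next coordinate. Laws with a finite first moment form $\calP_1(\R^{dT})$, and $\calN_\sigma$ is the centered Gaussian law with covariance $\sigma^2I$. We write $\E_t$ and $\sP_t$ for conditioning on the underlying process up to time $t$. The Doob decomposition of a bounded adapted process $Z$ is $Z_t=Z_0+M^Z_t-A^Z_t$, where
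\[
M^Z_t=\sum_{s<t}(Z_{s+1}-\E_sZ_{s+1}),\qquad A^Z_t=\sum_{s<t}(Z_s-\E_sZ_{s+1}).
\]
Thus $A^Z_{t+1}$ is known at time $t$, and $A^Z$ is nondecreasing when $Z$ is a supermartingale. Arithmetic, comparison and rounding of real numbers count as single operations.

\section{Main results}
\label{sec:main}
\begin{definition}[Optimal stopping value]
A \textit{payoff} is a family $g=(g_t)_{t=0}^T$ of Borel functions $g_t\colon\R^{dt}\to[0,1]$. For $X\sim\mu$, let
\[
v(\mu,g)=\sup_\tau\E[g_\tau(X_{1:\tau})],
\]
where $\tau$ ranges over the stopping times of $X$ with values in $\{0,\dots,T\}$.
\end{definition}
The \textit{Snell envelope} is given by $V_T=g_T$ and $V_t=\max\{g_t,\E_tV_{t+1}\}$. It is the smallest supermartingale above $g$, and $V_0=v(\mu,g)$.

For $\mu,\nu\in\calP_1(\R^{dT})$, the distance $\AW_1(\mu,\nu)$ is the infimum of $\E\|X-Y\|$ over bicausal couplings. These are the couplings under which, given $(X_{1:t},Y_{1:t})$, the next coordinates have laws $\mu_{X_{1:t}}$ and $\nu_{Y_{1:t}}$. Under such a coupling both Snell envelopes remain supermartingales in the joint filtration. Hence, if every $g_t$ is $1$-Lipschitz,
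\begin{equation}
\label{eq:lip}
|v(\mu,g)-v(\nu,g)|\le\AW_1(\mu,\nu).
\end{equation}

\begin{example}
\label{ex:aw}
Let $\mu$ be uniform on $[0,1]^{dT}$, and let $\nu$ have $N$ atoms and satisfy $\AW_1(\mu,\nu)\le\eps$. By Markov's inequality, at least half of the mass of $\mu$ lies within $2\eps$ of the atoms. Comparing volumes gives $N\ge\frac12(4\eps)^{-dT}$. So no method that certifies a scenario tree through \eqref{eq:lip} has polynomial cost.
\end{example}

\begin{definition}[Sampled trees]
A \textit{sampled tree} starts from the empty history. A \textit{draw} selects a node $x_{1:t}$ of the tree with $t<T$ and gives it a new child $x_{1:t+1}$, where $x_{t+1}\sim\mu_{x_{1:t}}$ is generated from fresh randomness. The \textit{size} is the number of draws. The tree is \textit{adaptive} if the selections may depend on earlier outcomes. It has \textit{fixed shape} if they are all made beforehand.
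\end{definition}
An estimator has access to $g$ and to the sampled tree, but not otherwise to $\mu$. We call it \textit{$\eps$-accurate} if, for every $\mu$ and $g$, it is within $\eps$ of $v(\mu,g)$ with probability at least $3/4$.

\subsection{Adaptive trees}
Our main result is proved in Section~\ref{sec:adaptive}, together with its two corollaries.

\begin{theorem}[Polynomial cost]
\label{thm:main}
There are absolute constants $C,\kappa$ and an algorithm with the following property. For all $d,T\in\N$, $\mu\in\calP(\R^{dT})$, payoffs $g$ and $\eps,\beta\in(0,1)$, it returns $\hat v$ with
\[
\sP\big(|\hat v-v(\mu,g)|>\eps\big)\le\beta,
\]
and it uses at most $C\,T^2\eps^{-\kappa}\log(2/\beta)$ draws, payoff evaluations and operations.
\end{theorem}

\begin{remark}
The algorithm uses a node only to read its payoff and to draw children. Thus $\R^d$ can be replaced by any standard Borel space. The exponent $\kappa$ given by our proof is very large, so the theorem settles the question of polynomial cost without providing a practical method. We do not know the best exponent. It is at least $2$, since estimating a mean is a special case.
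\end{remark}

\begin{corollary}[Stopping rules]
\label{cor:rule}
There is a randomized stopping rule with expected payoff at least $v(\mu,g)-\eps$, each of whose decisions is computed from the current history at cost $O(T^2\eps^{-\kappa}\log(2T/\eps))$.
\end{corollary}

Now let $\mu^N$ be the empirical measure of $N$ independent paths from $\mu\in\calP_1(\R^{dT})$. The smoothed empirical measure $\mu^N*\calN_\sigma$ is not discrete, but its conditional laws are easy to sample.

\begin{corollary}[Smoothed empirical measures]
\label{cor:semp}
Let every $g_t$ be $1$-Lipschitz. From the $N$ paths and a bandwidth $\sigma$ one can compute, in time polynomial in $(N,d,T)$, a number $\hat v_N$ such that:
\begin{enumerate}[label=(\roman*)]
\item if $\sigma=N^{-1/(dT+2)}$, then $\hat v_N\to v(\mu,g)$ almost surely;
\item if $\sigma\in(0,1]$ is fixed and $\mu$ has compact support, then $\E|\hat v_N-v(\mu*\calN_\sigma,g)|=O(N^{-1/2})$, with a constant depending on $d,T,\sigma$ and the support.
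\end{enumerate}
\end{corollary}

\begin{example}[Continuous exercise]
Let $B$ be a $d$-dimensional Brownian motion and $\phi\colon\R^d\to[0,1]$ be $1$-Lipschitz. Rounding a stopping time $\tau\le1$ up to a multiple of $1/T$ changes $\E\phi(B_\tau)$ by at most $\sqrt{d/T}$. With $T=\lceil d/\eps^2\rceil$, Theorem~\ref{thm:main} computes $\sup_{\tau\le1}\E\phi(B_\tau)$ within $2\eps$, with probability $3/4$, from $O(d^2\eps^{-\kappa-4})$ Gaussian vectors and evaluations of $\phi$. Thus pointwise evaluation in the obstacle problem for the heat equation is free of the curse of dimensionality. Since $T$ grows with $1/\eps$ here, it matters that the cost is polynomial in both.
\end{example}

\subsection{Trees of fixed shape}
Like an empirical measure, a tree of fixed shape can be sampled before the payoff is known. Our construction of such trees rests on the following formula.

\begin{theorem}[Dual iteration]
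\label{thm:dual}
Let $U^0\equiv1$ and
\[
U^{k+1}_t=\E_t\Big[\max_{t\le s\le T}\Big(\max\{g_s,\,U^k_s-2^{-k}\}-M^{U^k}_s+M^{U^k}_t\Big)\Big].
\]
Then $V_t\le U^k_t\le V_t+2^{-k}$ for all $k$ and $t$.
\end{theorem}

\begin{theorem}[Size of trees of fixed shape]
\label{thm:fixed}
Let $T\in\N$.
\begin{enumerate}[label=(\roman*)]
\item For $\eps\in(0,1)$ there is a fixed shape of size at most $(20T/\eps)^{3\lceil\log_2(6/\eps)\rceil}$ that admits an $\eps$-accurate estimator in every dimension.
\item For $1\le k\le T-1$, a fixed shape that admits a $4^{-k-1}$-accurate estimator has at least $\binom{T-1}{k}$ leaves. This holds already for $d=1$ and a single $1$-Lipschitz payoff.
\item For $T\ge2$, no number of independent paths admits a $\frac1{16}$-accurate estimator.
\end{enumerate}
\end{theorem}
Both theorems are proved in Section~\ref{sec:fixed}. For $T\ge1/\eps\ge16$, take $k=\lfloor\log_4(1/\eps)\rfloor-1$ in (ii). Then $\binom{T-1}{k}\ge T^{k/2}$, so the optimal size is $T^{\Theta(\log(1/\eps))}$. Part (iii) shows that conditional draws cannot be removed from Theorem~\ref{thm:main}. Table~\ref{table:sizes} summarizes the situation.

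\begin{table}[H]
\centering
\begin{tabular}{lll}
\toprule
Scenarios & Worst-case number for accuracy $\eps$ & Source\\
\midrule
independent paths & no finite number & Theorem~\ref{thm:fixed}\\
tree within $\eps$ in $\AW_1$ & at least $\frac12(4\eps)^{-dT}$ & Example~\ref{ex:aw}\\
complete random tree & $(T/\eps)^{O(T)}$ & \cite{BG97}\\
nested dual expansion & $e^{O(\eps^{-2})}T^{O(1/\eps)}$ & \cite{GC18}\\
best fixed shape & $T^{\Theta(\log(1/\eps))}$ & Theorem~\ref{thm:fixed}\\
adaptive tree & $O(T^2\eps^{-\kappa})$ & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\caption{Scenarios used for optimal stopping when $T\ge1/\eps\ge16$.}
\label{table:sizes}
\end{table}

\section{Reducing the horizon}
\label{sec:horizon}
From here until the end of the proof of Theorem~\ref{thm:main}, we divide the payoff by $\eps$ and write $V$ and $v$ for the rescaled Snell envelope and value. The task is to find $v$ within $1$. For a history $y$ of length $t$ we write $V(y)=V_t(y)$.

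\subsection{Representations}
A \textit{stopping problem} consists of a Markov chain $\xi_0,\dots,\xi_H$ on a standard Borel space, whose state records its time index, and a bounded payoff $G_t=G(\xi_t)$. The initial state may be random. A draw produces either an initial state or a successor of a given state. The value is $\val(G)=\sup_\tau\E G_\tau$.

We often \textit{attach} a random variable to a state. This means that it is generated from fresh randomness, with a law depending only on that state. The chain remains Markov, with the same kernels, in the enlarged filtration. Consequently martingales, supermartingales, Snell envelopes and the value are unaffected by the enlargement.

\begin{definition}[Representation]
A \textit{representation of type $(R,H,\delta)$} is a stopping problem of horizon $H$ from whose state $\xi_t$ one can read a history $y_t$ of the original process and a number $c_t$, and for which there is a process $S_t=S(\xi_t)$ such that:
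\begin{enumerate}[label=(R\arabic*)]
\item $S$ is a supermartingale, $S_0=v$, and $v-R/2\le G_t\le S_t\le v+R/2$ for all $t$;
\item $\val(G)\ge v-\delta$;
\item $|V(y_t)-c_t-S_t|\le\delta$ for all $t$.
\end{enumerate}
\end{definition}
The algorithm knows neither $S$ nor $v$. By (R1) and (R2), $v-\delta\le\val(G)\le v$. Condition (R3) lets us estimate $S$ by solving the \textit{original} problem from the history $y_t$. The original problem is itself a representation of type $(R,T,0)$ for every $R\ge2/\eps$, with $S=V$ and $c=0$.

\subsection{Marked times}
Waiting costs little when the current level of the payoff is likely to be reached again. We use this to discard most decision times.

Consider a stopping problem whose payoff lies in an interval of length $R$, and let $m\in\N$. Put $a=R/m$ and $h_t=a\lfloor G_t/a\rfloor$, and let $W$ be the Snell envelope of $h$. Define
\[
p_t=\sP_t(h_s<h_t\text{ for all }s>t),\qquad q_t=1-(1-p_t)^m .
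\]
We attach to $\xi_t$ a \textit{mark} with probability $q_t$. To do so, we draw $m$ independent continuations from $\xi_t$, mark $t$ if at least one of them stays strictly below $h_t$, and discard the continuations. This takes at most $mH$ draws. The time $H$ is always marked. Let $\sigma(t)$ be the first marked time $s\ge t$. The symbol $\E_t$ does not condition on the marks.

\begin{lemma}
\label{lem:marks}
The marks have the following properties.
\begin{enumerate}[label=(\roman*)]
\item Their expected number is $\E\sum_{t=0}^Hq_t\le m(m+1)$.
\item $\E_tW_{\sigma(t)}\ge W_t-a$ for all $t$.
\item The first marked time $\tau$ with $W_\tau=h_\tau$ satisfies $\E G_\tau\ge\val(G)-2a$.
\end{enumerate}
\end{lemma}
\begin{proof}
The process $h$ takes at most $m+1$ values, and these lie in an interval of length $R$. Along any path, the times $t$ such that $h_s<h_t$ for all $s>t$ carry distinct values of $h$. Hence $\E\sum_tp_t\le m+1$. Since $q_t\le mp_t$, this proves (i).

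For $t<H$ let $\Delta_t=W_t-\E_tW_{t+1}=(h_t-\E_tW_{t+1})^+$. Stopping at the first $s>t$ with $h_s\ge h_t$, or at $H$ if there is none, shows that $\E_tW_{t+1}\ge h_t-Rp_t$. So $\Delta_t\le amp_t$. Moreover $(1-p_t)^m(1+mp_t)\le(1-p_t^2)^m\le1$, that is, $(1-q_t)mp_t\le q_t$. As $\Delta_t=0$ when $W_t\ne h_t$, we obtain
\[
(1-r_t)\Delta_t\le a\,r_t\qquad\text{both for }r_t=q_t\text{ and for }r_t=q_t\ind_{\{W_t=h_t\}}.
\]
For either choice, set $F_H=W_H$ and $F_t=r_tW_t+(1-r_t)\E_tF_{t+1}$. Then $W_t-F_t\le a$ by backward induction, because
\[
W_t-F_t=(1-r_t)\big(\Delta_t+\E_t[W_{t+1}-F_{t+1}]\big)\le ar_t+(1-r_t)a .
\]
For the first choice, $F_t=\E_tW_{\sigma(t)}$, which gives (ii). For the second, $\E F_0=\E W_\tau=\E h_\tau$. Thus $\E G_\tau\ge\E W_0-a\ge\val(G)-2a$, which is (iii).
\end{proof}

\begin{lemma}[Horizon reduction]
\label{lem:horizon}
From a representation of type $(R,H,\delta)$ and $m\in\N$ one obtains a representation of type $(R,\,m^2(m+1),\,\delta+3R/m)$. Each of its draws takes at most $2mH^2$ draws of the given one.
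\end{lemma}
\begin{proof}
Let $\sigma_0=0$, and let $\sigma_{j+1}$ be the first marked time after $\sigma_j$, with $\sigma_{j+1}=H$ if $\sigma_j=H$. The new chain is $(j,\xi_{\sigma_j})$ for $j\le H'=m^2(m+1)$, and it inherits $G,S,y,c$. It is Markov with respect to the filtration $(\mathcal G_{\sigma_j})_j$, where $\mathcal G$ is generated by $\xi$ and the marks. A transition takes at most $H(1+mH)\le2mH^2$ draws. Condition (R1) follows from optional sampling, and (R3) is inherited.

Let $\tau$ be as in Lemma~\ref{lem:marks}(iii) and $J=\min\{j:\sigma_j=\tau\}$. This is a stopping time of $(\mathcal G_{\sigma_j})_j$, and it is at most the number of marks. Hence $\sP(J>H')\le1/m$ by Lemma~\ref{lem:marks}(i). Stopping the new chain at $J\wedge H'$ therefore earns at least $\E G_\tau-R/m\ge\val(G)-3R/m$, which proves (R2).
\end{proof}

\section{Reducing the range}
\label{sec:range}
Throughout this section $n\ge10^4$ is a real number, and we are given a representation of type $(n^{10},H,\delta)$ with $\delta\le1$. An \textit{estimate with tolerance $\gamma$} of a function of the state is an attached random variable that is surely within $\gamma$ of it. We take such estimates as given here. Section~\ref{sec:adaptive} produces them and accounts for their failures.

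\subsection{An approximate Doob martingale}
\begin{lemma}
\label{lem:raise}
Using one estimate of $V(y_t)$ with tolerance $n/4$ per draw, one obtains a representation of the same type in which
\begin{equation}
\label{eq:tight}
S_t-n\le G_t\le S_t\qquad\text{for all }t.
\end{equation}
\end{lemma}
\begin{proof}
Make the estimate $\hat V_t$ part of the state. By (R3), $|\hat V_t-c_t-S_t|\le n/2$. Replace $G_t$ by $\max\{G_t,\hat V_t-c_t-n/2\}$. The new payoff satisfies \eqref{eq:tight} and is at least the old one, so (R1)--(R3) persist.
\end{proof}

Assume \eqref{eq:tight} from now on. We would like to subtract $M^S$ from the payoff, but it is unknown. The martingale $M^G$ is a poor substitute, because the error $S-G$ can fluctuate at every step. We average these fluctuations out with a second, much sparser, family of marks.

\begin{lemma}
\label{lem:energy}
Use the marks of Section~\ref{sec:horizon} with $R=n^{10}$ and $m=\lceil n^4\rceil$, and let $U_t=\E_tG_{\sigma(t)}$. Then
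\[
0\le S_t-U_t\le3n^6\quad\text{for all }t,\qquad\E\big[(M^S_H-M^U_H)^2\big]\le13n^{16}.
\]
\end{lemma}
\begin{proof}
Put $D=S-U$. Since $G\le S$ and $S$ is a supermartingale, $D\ge0$. For the same reason $W\le S$, so $G\ge W-n$ by \eqref{eq:tight}. Also $W\ge h\ge S-n-a$. By Lemma~\ref{lem:marks}(ii),
\[
U_t\ge\E_tW_{\sigma(t)}-n\ge W_t-a-n\ge S_t-2a-2n.
\]
As $a\le n^6$, this gives $D\le b:=3n^6$.

For $t<H$ we have $U_t=q_tG_t+(1-q_t)\E_tU_{t+1}$. Therefore
\[
U_t-\E_tU_{t+1}=q_t(G_t-\E_tU_{t+1})\ge q_t(S_t-n-\E_tS_{t+1})\ge-nq_t,
\]
and so $(D_t-\E_tD_{t+1})^+\le S_t-\E_tS_{t+1}+nq_t$. Summing and using (R1) and Lemma~\ref{lem:marks}(i),
\[
\E\sum_{t<H}(D_t-\E_tD_{t+1})^+\le n^{10}+nm(m+1)\le2n^{10}.
\]
Finally $M^S-M^U=M^D$, and orthogonality of martingale increments gives
\begin{align*}
\E[(M^D_H)^2]&=\sum_{t<H}\E\big[D_{t+1}^2-(\E_tD_{t+1})^2\big]
=\E[D_H^2-D_0^2]+\sum_{t<H}\E\big[D_t^2-(\E_tD_{t+1})^2\big]\\
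&\le b^2+2b\,\E\sum_{t<H}(D_t-\E_tD_{t+1})^+\le9n^{12}+12n^{16}\le13n^{16}.\qedhere
\end{align*}
\end{proof}

\subsection{Subtracting the martingale}
By the Markov property, $U_t$ and $C_t:=\E_tU_{t+1}$ are functions of $\xi_t$.

\begin{lemma}[Range reduction]
\label{lem:range}
Assume \eqref{eq:tight}. One obtains a representation of type $(n^9,H,\delta+1302/n)$, each of whose draws takes at most one draw of the given representation and one estimate each of $U_t$ and $C_t$ with tolerance $1/(4nH)$.
\end{lemma}
\begin{proof}
Attach the estimates $\hat U_t$ and, for $t<H$, $\hat C_t$. Put
\[
\hat M_t=\sum_{s<t}(\hat U_{s+1}-\hat C_s),\qquad\hat A_t=\sum_{s<t}(\hat U_s-\hat C_s).
\]
These are within $1/(2n)$ of $M^U_t$ and $A^U_t$, respectively. Let $\rho$ be the first $t<H$ with $|\hat A_{t+1}|>n^9/4$, and $\rho=H$ if there is none. It is a stopping time, since $\hat A_{t+1}$ is known at time $t$.

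The new state at time $t$ consists of $t$ and of the states and estimates up to time $u=t\wedge\rho$. (It is stored as a pointer to its parent, the new data, and the two running sums.) Define
\[
G'_t=G_u-\hat M_u-\frac1{2n},\qquad S'_t=S_u-M^U_u,\qquad y'_t=y_u,\qquad c'_t=c_u+\hat M_u .
\]
Condition (R3) holds with $\delta+1/(2n)$.

We check (R1). The process $S'$ is a stopped supermartingale with $S'_0=v$, and $S'-n-1\le G'\le S'$. With $D=S-U$, the Doob decomposition of $U$ gives
\[
S'_t=v+D_u-D_0-A^U_u .
\]
Since $u\le\rho$, we have $|A^U_u|\le n^9/4+1$. By Lemma~\ref{lem:energy}, both $S'_t$ and $G'_t$ are within $3n^6+n^9/4+n+2\le n^9/2$ of $v$.

It remains to check (R2). Let $\tau$ be an optimal stopping time for $G$. On $\{\rho<\tau\}$ we have $G_\rho\ge S_\rho-n$, and $S_\rho$ dominates the conditional expectation of $G_\tau$ at time $\rho$. As $\E M^U_{\tau\wedge\rho}=0$, it follows that
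\begin{equation}
\label{eq:loss}
\val(G')\ge\E G'_{\tau\wedge\rho}\ge\E G_{\tau\wedge\rho}-\frac1n\ge\val(G)-n\,\sP(\rho<\tau)-\frac1n .
\end{equation}
On $\{\rho<\tau\}$ we have $\rho+1\le\tau$ and $|A^U_{\rho+1}|>n^9/4-1$. Now $A^U_t=A^S_t-M^D_t+D_t-D_0$, and $A^S$ is nonnegative and nondecreasing. So on this event
\[
A^S_\tau+\max_t|M^D_t|>\frac{n^9}4-1-3n^6\ge\frac{n^9}5 .
\]
We have $\E A^S_\tau=v-\E S_\tau\le v-\val(G)\le1$. Markov's inequality, Doob's maximal inequality and Lemma~\ref{lem:energy} give
\[
\sP(\rho<\tau)\le\frac{10}{n^9}+\frac{100\cdot13n^{16}}{n^{18}}\le\frac{1301}{n^2}.
\]
Inserting this into \eqref{eq:loss} proves (R2).
\end{proof}

\section{Adaptive trees}
\label{sec:adaptive}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:mc}(ii), it suffices to construct a procedure $\mathsf{Solve}(\eps)$ of cost $O(T^2\eps^{-\kappa})$ that is $\eps$-accurate for all problems of horizon at most $T$. Applied to the conditional law given a history $y$, it then estimates the Snell envelope at $y$. If $\eps\ge1$ or the horizon is zero, the procedure returns the payoff at the root. Otherwise it will call $\mathsf{Solve}(\eps')$ only for $\eps'\ge2500\,\eps$. We may thus assume by induction that these calls are $\eps'$-accurate.

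\medskip\noindent\textit{Step 1: the rounds.}
Let $n_0=10^4$ and $n_{i+1}=n_i^{10/9}$. Then $n_{i+1}\ge2n_i$, so $\sum_i1/n_i\le2/n_0$. Let $I$ be the least index with $n_I^{10}\ge2/\eps$. If $I\ge1$, then $n_I^9=n_{I-1}^{10}<2/\eps$. Hence $n_I\le n_0/\eps$ in all cases.

Start from the original problem, a representation of type $(n_I^{10},T,0)$, and perform rounds $i=I,I-1,\dots,0$. Round $i$ takes $n=n_i$ and applies, in this order,
\begin{enumerate}[label=(\alph*)]
\item Lemma~\ref{lem:horizon} with $m=\lceil n^{11}\rceil$, after which the horizon is at most $n^{34}$;
\item Lemma~\ref{lem:raise};
\item Lemma~\ref{lem:range}, after which the range is $n^9$.
\end{enumerate}
Since $n_i^9=n_{i-1}^{10}$, the output of a round is a valid input for the next. Round $i$ increases $\delta$ by at most $1305/n_i$, so $\delta\le1/2$ throughout. The rounds only define samplers: a state is generated when a later stage asks for it.

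The final representation has range $n_0^9$ and horizon at most $n_0^{34}$. By Lemma~\ref{lem:mc}(iii), an absolute number $K$ of its draws gives its value within $1/2$ with probability at least $7/8$. In that case the result is within $1$ of $v$. The procedure returns this result multiplied by $\eps$.

\medskip\noindent\textit{Step 2: the estimates.}
Let $\lambda\ge1$ be an absolute constant, chosen in Step 3. In a round with parameter $n$, we compute every estimate so that it misses its tolerance with probability at most $n^{-3\lambda}$.

In (b), we run $\mathsf{Solve}(n\eps/4)$ on the original problem from the history $y_t$, take the median of $\lceil24\lambda\log n\rceil\le n^\lambda$ independent runs, and divide by $\eps$. Lemma~\ref{lem:mc}(ii) gives the required probability.

In (c), an unbiased sample of $U_t$ is obtained by running the chain produced in (b) from $\xi_t$, with fresh marks, and reading the payoff at the first marked time. For $C_t$ we do the same from a fresh successor. The samples lie in an interval of length $n^{10}$, and we average as many as Lemma~\ref{lem:mc}(i) requires.

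To apply the lemmas of Section~\ref{sec:range}, consider the \textit{ideal run}, in which every estimate that misses its tolerance is replaced by the quantity being estimated. This is defined successively in rounds $I,\dots,0$, and $U_t,C_t$ always refer to the ideal chain constructed so far. In the ideal run the conclusions of Step 1 hold, and each estimate is replaced with conditional probability at most $n^{-3\lambda}$. If the actual and the ideal run use the same randomness, they coincide unless a replacement occurs in the ideal run.

\medskip\noindent\textit{Step 3: counting.}
Consider a round with parameter $n$ whose input has horizon $H$. After (a), the horizon, the range, the inverse tolerances and the number of continuations per mark are bounded by fixed powers of $n$. Also $\log(2n^{3\lambda})\le\lambda n$. So there is an absolute constant $c$, independent of $\lambda$, such that one draw from the output of the round takes
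\begin{itemize}
\item at most $\lambda n^c$ estimates of that round, of the kinds (b) and (c) together, and
\item at most $\lambda n^cH^2$ draws from its input and further operations, not counting the work for the estimates in (b).
\end{itemize}
Here $H=T$ in round $I$, and $H\le n_{i+1}^{34}\le n_i^{38}$ in round $i<I$. Fix $\lambda$ so large that
\[
K\le n_0^\lambda\qquad\text{and}\qquad\lambda n^{c+76}\le n^{\lambda/9}\quad\text{for all }n\ge n_0 .
\]
We claim that at most $n_i^\lambda$ draws are requested from the output of round $i$. This holds for $i=0$. If it holds for some $i<I$, then the number of draws from the input of round $i$ is at most $n_i^\lambda\cdot\lambda n_i^{c+76}\le n_i^{10\lambda/9}=n_{i+1}^\lambda$. The claim follows.

Consequently round $i$ makes at most $n_i^{2\lambda}$ estimates in total. The probability of any replacement is at most $\sum_in_i^{-\lambda}\le1/8$. Together with Step 1, this shows that $\mathsf{Solve}(\eps)$ is $\eps$-accurate.

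\medskip\noindent\textit{Step 4: the cost.}
Let $Q(\eps)$ be the worst-case cost of $\mathsf{Solve}(\eps)$ over horizons at most $T$. Round $i$ calls $\mathsf{Solve}(n_i\eps/4)$ at most $n_i^{3\lambda}$ times. All other work, including the calls with $n_i\eps/4\ge1$, costs $O(T^2n_I^{3\lambda})$. Since $n_I\le n_0/\eps$, there is an absolute constant $C_0$ such that, for $\eps<1$,
\[
Q(\eps)\le C_0T^2\eps^{-3\lambda}+\sum_{i:\,n_i\eps<4}n_i^{3\lambda}\,Q(n_i\eps/4).
\]
Let $\kappa=8\lambda$. As $n_i/4\ge n_i^{1/2}$, we have $\sum_in_i^{3\lambda}(n_i/4)^{-\kappa}\le\sum_in_i^{-\lambda}\le1/2$. Induction along the recursion now gives $Q(\eps)\le2C_0T^2\eps^{-\kappa}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rule}]
We return to the original units. At each time $t<T$, compute an estimate $\hat V_t$ of $V_t$ with accuracy $\eps/3$ and failure probability $\eps/(3T)$. Stop if $g_t\ge\hat V_t-\eps/3$, and stop at $T$ in any case. Suppose first that inaccurate estimates are replaced by $V_t$. The resulting time $\tau$ is no later than the first time at which $g=V$, and $V$ is a martingale up to that time. Moreover $g_\tau\ge V_\tau-2\eps/3$. Hence $\E g_\tau\ge V_0-2\eps/3$. The actual rule differs from this one with probability at most $\eps/3$.
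\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:semp}]
Let $X^{(1)},\dots,X^{(N)}$ be the paths. To draw from $\mu^N*\calN_\sigma$ at $x_{1:t}$, choose $i$ with probability proportional to $\exp(-\sum_{s\le t}|x_s-X^{(i)}_s|^2/2\sigma^2)$ and add Gaussian noise to $X^{(i)}_{t+1}$. If the weights are stored with each node, this takes $O(Nd)$ operations, exponentials and standard random variates. Apply Theorem~\ref{thm:main} with $\eps=N^{-1/2}$ and $\beta=N^{-2}$, and clip the output to $[0,1]$.

By \cite{Hou24}, $\AW_1(\mu,\mu^N*\calN_\sigma)\to0$ almost surely in the setting of (i), and $\E\,\AW_1(\mu*\calN_\sigma,\mu^N*\calN_\sigma)=O(N^{-1/2})$ in the setting of (ii). Both claims follow from \eqref{eq:lip}, with the Borel--Cantelli lemma for (i).
\end{proof}

\section{Trees of fixed shape}
\label{sec:fixed}
\subsection{Halving the error}
\begin{lemma}
\label{lem:half}
Let $\eta>0$, let $U$ be a supermartingale with $V\le U\le V+\eta$, and put
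\[
Y_t=\max_{t\le s\le T}\big(\max\{g_s,U_s-\eta\}-M^U_s+M^U_t\big).
\]
Then $U_t-\eta\le Y_t\le U_t$, and $U'_t=\E_tY_t$ is a supermartingale with $V\le U'\le V+\eta/2$.
\end{lemma}
\begin{proof}
We have $Y_t\ge g_t$ and $Y_t\ge Y_{t+1}-(M^U_{t+1}-M^U_t)$. So $U'$ is a supermartingale above $g$, and hence above $V$.

Fix $t$. Let $\tilde g=\max\{g,U-\eta\}\le V$, $Z=U-\tilde g\in[0,\eta]$, and $B_s=A^U_s-A^U_t$. Then $\tilde g_s-M^U_s+M^U_t=U_t-Z_s-B_s$. Therefore
\[
Y_t=U_t-\Lambda,\qquad\text{where }\Lambda=\min_{s\ge t}(Z_s+B_s)\in[0,\eta].
\]
Put $w=U_t-V_t\in[0,\eta]$. Every stopping time $\tau\ge t$ satisfies $\E_t[Z_\tau+B_\tau]=U_t-\E_t\tilde g_\tau\ge w$.

Given $x\ge0$, let $\tau$ be the first $s\ge t$ at which $Z_s+B_s\le x$, or $s=T$, or $B_{s+1}>x$. It is a stopping time, and $B_\tau\le x$. If $\Lambda\le x$, then $\tau$ is the first time with $Z_s+B_s\le x$, because $B$ is nondecreasing and $Z\ge0$. Thus $Z_\tau+B_\tau\le x+\eta\ind_{\{\Lambda>x\}}$, and so $\sP_t(\Lambda>x)\ge(w-x)/\eta$. Integrating over $x\in[0,w]$ gives $\E_t\Lambda\ge w^2/(2\eta)$. We conclude that
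\[
U'_t-V_t=w-\E_t\Lambda\le w-\frac{w^2}{2\eta}\le\frac\eta2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
Apply Lemma~\ref{lem:half} inductively with $U=U^k$ and $\eta=2^{-k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}(i)]
Let $L=\lceil(48T/\eps)^2\rceil$, $\eta_0=1$ and $\eta_{k+1}=\eta_k/2+\eps/12$. Then $\eta_k\le\min\{1,2^{-k}+\eps/6\}$.

We define a \textit{sample of level $k$} at any node. At level $0$ it equals $1$. For level $k+1$ at a node of time $t$, draw one path from that node to time $T$. At each time $s\ge t$ of this path, let $\hat U_s$ be the mean of $L$ independent samples of level $k$. For $s<T$, let $\hat C_s$ be the mean of $L$ further samples of level $k$, each taken at a fresh child. The sample is
\[
\hat Y_t=\max_{t\le s\le T}\Big(\max\{g_s,\hat U_s-\eta_k\}-\sum_{r=t}^{s-1}(\hat U_{r+1}-\hat C_r)\Big).
\]
We claim that the mean of a sample of level $k$, as a function of the node, is a supermartingale between $V$ and $V+\eta_k$, and that its standard deviation is at most $\eta_k$.

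This is clear for $k=0$. Assume it for $k$, and call the mean $U$. We have $\hat Y_t\ge g_t$ and $\hat Y_t\ge\hat Y_{t+1}-(\hat U_{t+1}-\hat C_t)$. Here $\hat Y_{t+1}$ is a sample of level $k+1$ at the next node, and the last bracket has mean zero. So the new mean is a supermartingale above $g$, hence above $V$.

Let $Y_t$ be as in Lemma~\ref{lem:half} with $\eta=\eta_k$. Given the path, $\hat U_s$ has mean $U_s$ and standard deviation at most $1/\sqrt L$. Since $0\le U\le2$, the average $\hat C_s$ has mean $\E_sU_{s+1}$ and standard deviation at most $\sqrt{2/L}$. The formula for $\hat Y_t$ is $1$-Lipschitz in $\hat U_t$ and in each $\hat C_s$. It is also $1$-Lipschitz in each $\hat U_s$ with $s>t$, because $u\mapsto\max\{g_s,u-\eta_k\}-u$ is $1$-Lipschitz. Hence
\[
\big(\E_t(\hat Y_t-Y_t)^2\big)^{1/2}\le\frac{T+1+\sqrt2\,T}{\sqrt L}\le\frac{4T}{\sqrt L}\le\frac\eps{12}.
\]
By Lemma~\ref{lem:half}, $Y_t$ has conditional mean at most $V_t+\eta_k/2$ and conditional standard deviation at most $\eta_k/2$. The claim for $k+1$ follows.

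For $k=\lceil\log_2(6/\eps)\rceil$ we have $\eta_k\le\eps/3$. By Chebyshev's inequality, one sample of level $k$ at the root is $\eps$-accurate. The shape of its tree is deterministic. If $N_k$ denotes the largest size of a sample of level $k$, then $N_0=0$ and $N_{k+1}\le T+TL+(2T+1)LN_k$. So $N_k+1\le(3TL)^k\le(20T/\eps)^{3k}$.
\end{proof}

\subsection{Lower bound}
Fix a finite rooted tree of depth at most $T$. We define recursively when a node $u$ of depth $s$ \textit{splits} a set $J\subseteq\{s,\dots,T-1\}$. Every node splits the empty set. It splits $J\ne\emptyset$ if some descendant of $u$ at depth $\min J$, possibly $u$ itself, has two children that both split $J\setminus\{\min J\}$.

\begin{lemma}
\label{lem:split}
The number of sets split by a node is at most the number of leaves of its subtree.
\end{lemma}
\begin{proof}
A leaf splits only the empty set. Let $u$ be an inner node of depth $s$, and let $J\subseteq\{s+1,\dots,T-1\}$. Then $u$ splits $J$ if and only if at least one child does, and $u$ splits $J\cup\{s\}$ if and only if at least two children split $J$. So the count for $u$ is at most the sum of the counts for its children.
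\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}(ii) and (iii)]
We show that a shape admits no $4^{-k-1}$-accurate estimator if its root fails to split some set $\{t_1<\dots<t_k\}\subseteq\{1,\dots,T-1\}$. With Lemma~\ref{lem:split} this gives (ii). It also gives (iii), since a tree of independent paths does not split $\{1\}$.

\medskip\noindent\textit{Two problems with different values.}
Fix a parameter $B_0\in\{0,1\}$, and let $B_1,\dots,B_k$ be fair coins. The coin $B_j$ is tossed at time $t_j$ if $B_{j-1}=1$, and at time $t_j+1$ if $B_{j-1}=0$. This is well defined, because $B_{j-1}$ is known by time $t_j$. The decision maker sees the tosses. The payoff is $B_k$ at time $T$, a constant $\ell_j$ at time $t_j$, and zero otherwise.

We choose the constants backwards. Put $t_0=0$, and let $w_j(b)$ be the best expected payoff from stopping after time $t_j$, given $B_j=b$. Then $w_k(b)=b$. Taking $\ell_j=\frac12(w_j(0)+w_j(1))$ gives
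\[
w_{j-1}(0)=\ell_j,\qquad w_{j-1}(1)=\tfrac12\big(\ell_j+w_j(1)\big).
\]
The gap shrinks by a factor $4$ at each step. So the values of the two problems differ by $w_0(1)-w_0(0)=4^{-k}$.

\medskip\noindent\textit{The payoffs on the tree have the same law.}
Sample either problem on the given shape and record only the payoffs. Let $u$ be a node of depth $t_j+1$ if $j\ge1$, or the root if $j=0$. Write $P_u^b$ for the law of the payoffs in its subtree, given $B_j=b$ at $u$. We claim that $P_u^0=P_u^1$ unless $u$ splits $\{t_{j+1},\dots,t_k\}$.

For $j=k$ there is nothing to prove. Let $j<k$, assume the claim for $j+1$, and suppose that $u$ does not split this set. Given $B_j=b$, the subtrees rooted at the descendants of $u$ of depth $t_{j+1}$ are independent. Fix such a descendant and let $z$ range over its children. The payoffs below it have law
\[
\tfrac12\bigotimes_zP_z^0+\tfrac12\bigotimes_zP_z^1\quad\text{if }b=1,\qquad\qquad\bigotimes_z\tfrac12(P_z^0+P_z^1)\quad\text{if }b=0 .
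\]
At most one child splits $\{t_{j+2},\dots,t_k\}$, so $P_z^0=P_z^1$ for all other children. The two laws therefore agree, which proves the claim. At the root, it says that the law of all the payoffs does not depend on $B_0$.

\medskip\noindent\textit{Hiding the coins.}
Sample the problem with parameter $B_0$ on the complete $L$-ary tree of depth $T$. Given the outcome, follow a uniformly random branch. Let $X_t$ be the payoff at its node of depth $t$, plus twice the index in $\{1,\dots,L\}$ of that node among its siblings. This defines a random law $\mu\in\calP(\R^T)$. Take $g_0=0$ and $g_t(x_{1:t})=\operatorname{dist}(x_t,2\mathbb Z)$, which is $1$-Lipschitz and recovers the payoff.

The history $X_{1:t}$ identifies the node. So $v(\mu,g)$ is the result of backward induction on the $L$-ary tree, and it tends to $w_0(B_0)$ in probability as $L\to\infty$, by Lemma~\ref{lem:mc}(iii).

Now sample the given shape from $\mu$. The indices are uniform and independent of the tosses. With probability tending to one, siblings receive distinct indices. Given any such indices, the payoffs have the law considered above. Hence, after averaging over $\mu$, the laws of the data for $B_0=0$ and $B_0=1$ are at total variation distance $o(1)$. A $4^{-k-1}$-accurate estimator, compared with the midpoint of $w_0(0)$ and $w_0(1)$, would identify $B_0$ with probability at least $3/4-o(1)$ in both cases. This is a contradiction.
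\end{proof}

\appendix
\section{Appendix}
\label{sec:appendix}
\begin{lemma}
\label{lem:mc}
Let $L\in\N$.
\begin{enumerate}[label=(\roman*)]
\item The mean of $L$ i.i.d.\ variables in an interval of length $R$ misses its expectation by more than $\gamma$ with probability at most $2e^{-2L\gamma^2/R^2}$.
\item If $L$ independent variables each lie in a given interval with probability at least $3/4$, then their median lies outside it with probability at most $e^{-L/8}$.
\item Consider a stopping problem of horizon $H$ with payoff $G$ in an interval of length $R$. Draw $L$ initial states, and draw $L$ successors of every state of time less than $H$. Run backward induction on these trees and average the results at the roots. The outcome $\hat w$ satisfies
\[
\E|\hat w-\val(G)|\le(H+1)R/\sqrt L .
\]
If the initial state is deterministic, a single tree satisfies the same bound.
\end{enumerate}
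\end{lemma}
\begin{proof}
Parts (i) and (ii) follow from Hoeffding's inequality. For (iii), let $e_t$ be the expected absolute difference between the computed value and the Snell envelope at a node of time $t$. Then $e_H=0$. The average of the Snell envelope over $L$ independent successors has conditional standard deviation at most $R/\sqrt L$, and taking a maximum with $G_t$ is $1$-Lipschitz. So $e_t\le e_{t+1}+R/\sqrt L$. Averaging over random initial states adds at most one more term $R/\sqrt L$.
\end{proof}

\end{document}
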